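\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{condition}{Condition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title{On the Existence and Non-Existence of Semimartingales\\ with Measurable Characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}
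\maketitle

\begin{abstract}
We determine when Krylov's existence theorem for diffusions with measurable coefficients extends to symmetric jumps. The components of a symmetric L\'evy triplet are weighted by a Borel coefficient with values in a closed convex set \(\cA\) of weights which are bounded above and away from zero. If \(\cA\) carries a bounded function which is strongly convex for the supremum norm, then solutions exist for every triplet and every absolutely continuous initial law, and for all initial laws if the L\'evy process has densities. No scaling assumption is needed. If \(\cA\) carries no such function, then every infinite symmetric L\'evy measure has a decomposition and a coefficient for which there is no solution, even locally in time and whatever the initial law. In particular, Krylov's theorem fails for uniformly elliptic stable-like kernels of every order and in every dimension.
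\end{abstract}

\section{Introduction}
There are two classical hypotheses under which a stochastic equation has a weak solution. The first is \emph{continuity} of the coefficients. It goes back to Skorokhod \cite{Sko} and it works for general semimartingales, see Jacod and Shiryaev \cite{JS} and Criens \cite{Cri}. The second is \emph{uniform ellipticity}: Krylov (see \cite{Kry}) proved that a diffusion with bounded and uniformly elliptic Borel coefficients always exists. His proof rests on an estimate for the time the process spends in sets of small Lebesgue measure. Jumps may be added as long as the diffusion part stays non-degenerate, see \cite{AP,LM}.

What happens for discontinuous characteristics in general is a question raised and left aside in \cite{Cri}. The pure jump counterpart of Krylov's setting is a jump kernel
\begin{equation}\label{eq:kernel}
k(t,X_{t-},y)\,\nu(dy),\qquad 0<\lambda\le k\le\Lambda,\qquad k(t,x,y)=k(t,x,-y),
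\end{equation}
where \(\nu\) is a symmetric L\'evy measure and \(k\) is a Borel function. For \(\nu(dy)=\|y\|^{-d-\alpha}dy\) these are symmetric stable-like kernels in the sense of \cite{BT}. Existence results without continuity are available in special situations, such as one-dimensional stable equations \cite{Zan} and kernels which are close to the stable kernel for small jumps \cite{Foo}. K\"uhn \cite{Kuh} proved a general existence theorem which takes a Krylov estimate as a hypothesis, and verified it for several classes of processes.

In analytic terms a Krylov estimate is an Aleksandrov--Bakelman--Pucci estimate. Guillen and Schwab \cite{GS} proved one for a finite-dimensional family of stable kernels. Recently, Jiang and Xu \cite{JX} showed that it fails for general stable-like kernels. Their kernel is smooth in \(x\) for every \(y\neq0\), so that its martingale problem does have solutions. To our knowledge, it has remained open whether \eqref{eq:kernel} always admits a solution, for any given infinite L\'evy measure.

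In this article we show that the answer is negative for \emph{every} infinite symmetric L\'evy measure, and we identify the hypothesis which has to be added to ellipticity. The model case is an operator
\[
\sum_{m=1}^\infty a_m(t,x)\,\cL^m,
\]
where the \(\cL^m\) generate symmetric L\'evy processes and the Borel coefficient \(a=(a_m)\) takes values in a closed convex set \(\cA\subset[\lambda,\Lambda]^{\mathbb N}\). We prove the following:
\begin{quote}
\emph{All martingale problems of this form are solvable for all absolutely continuous initial laws if, and only if, \(\cA\) carries a bounded function which is strongly convex for the supremum norm.}
\end{quote}
The same condition is equivalent to the validity of a Krylov-type estimate for all these problems. The criterion does not change if the dimension and the total L\'evy measure are prescribed, provided the latter is infinite. It holds whenever \(\cA\) is finite-dimensional, which is the situation of Krylov's theorem. For a product of intervals it holds exactly when their lengths are square summable.

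For the existence part we smooth the marginal laws with a semigroup and compare two entropy productions. For local operators and the heat flow this idea is due to Gennaioli and Rindler \cite{GR} and De Philippis, Gennaioli, Pigati and Rindler \cite{DGPR}. Arguments of this type led to the kinetic Krylov estimates of Hao and Zhang \cite{HZ} and of Loher, Mooney, Mouhot, Niebel, Silvestre and Zhu \cite{LMM}. Our contribution is a two-point inequality which sees neither the L\'evy measure nor the dimension, and which uses exactly the convexity that turns out to be necessary. For the non-existence part we adapt the duality between convex functions and martingale inequalities of Pisier \cite{Pis}, see also \cite{SST}, and we transfer the resulting martingales to widely separated frequencies. Oscillations on separated scales also underlie the counterexamples to a priori estimates in \cite{JX} and in \cite{DJK}, where Dong, Jung and Kim, building on an example of C.~Liu, find a square summability threshold for the \(L^p\)-theory of continuous kernels. To exclude all solutions, we switch the oscillations on only on a set which they force the process to avoid, and in which the unperturbed process spends almost all of its time.

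We point out the limits of our results. We only treat symmetric jumps and we say nothing about uniqueness. Moreover, the criterion is necessary for solvability under \emph{all} decompositions of a L\'evy measure. For one particular decomposition less may suffice.

Section \ref{sec:main} contains the setting, the main results and applications. The two main theorems are proven in Sections \ref{sec:ex} and \ref{sec:nonex}, and Appendix \ref{app} contains an example concerning the initial law. For semimartingale terminology we follow \cite{JS}.

\section{Formulation of the Main Results}\label{sec:main}
\subsection{The Mathematical Setting}
We write \(X\) for the coordinate process on the Skorokhod space \(\Omega\) of c\`adl\`ag paths in \(\R^d\), and we use the right-continuous filtration generated by \(X\). Characteristics refer to a fixed odd continuous truncation function, and \emph{local characteristics} \((b,c,K)\) are their densities with respect to \(dt\). The Euclidean norm is \(\|\cdot\|\) and the supremum norm is \(\|\cdot\|_\infty\).

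We fix constants \(0<\lambda\le\Lambda<\infty\), a space \(M\) of \emph{marks} with a countably generated \(\sigma\)-field \(\mathcal M\), and a non-empty convex set \(\cA\) of measurable functions \(M\to[\lambda,\Lambda]\). We call \(\cA\) \emph{closed} if it is closed under uniform convergence.

\begin{definition}
A \emph{noise} is a pair \((\Sigma,F)\) of the following kind:
\begin{enumerate}
\item[(i)] \(\Sigma\) is a finite measure on \(M\) with values in the symmetric non-negative definite \(d\times d\) matrices.
\item[(ii)] \(F\) is a measure on \((\R^d\setminus\{0\})\times M\) which is invariant under \((y,m)\mapsto(-y,m)\) and satisfies \(\int(1\wedge\|y\|^2)F(dy,dm)<\infty\).
\end{enumerate}
\end{definition}

Thus, a noise is a symmetric L\'evy triplet decomposed according to marks. For a bounded measurable \(a\colon M\to\R\) we set
\[
c^a\triangleq\int_M a(m)\,\Sigma(dm),\qquad K^a(dy)\triangleq\int_M a(m)\,F(dy,dm),
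\]
and we define the corresponding operator and symbol by
\begin{align*}
\cL_af(x)&\triangleq\frac12\operatorname{tr}\big(c^a\nabla^2f(x)\big)+\frac12\int\big(f(x+y)+f(x-y)-2f(x)\big)K^a(dy),\\
\psi_a(\xi)&\triangleq\frac12\langle c^a\xi,\xi\rangle+\int\big(1-\cos\langle\xi,y\rangle\big)K^a(dy).
\end{align*}
For \(a\equiv1\) we simply write \(\cL\) and \(\psi\). Let \(p_t\) be the probability measure with Fourier transform \(e^{-t\psi}\).

The basic example comes from a symmetric L\'evy measure \(\nu\) and a \emph{marking}, by which we mean an even measurable map \(\ell\colon\R^d\to M\). The \emph{noise of \((\nu,\ell)\)} is given by \(\Sigma=0\) and \(F(dy,dm)=\nu(dy)\delta_{\ell(y)}(dm)\). In this case \(K^a(dy)=a(\ell(y))\nu(dy)\), while \(\psi\) and \(p_t\) do not depend on \(\ell\).

\begin{definition}\label{def:sol}
Fix a noise and a probability measure \(\eta\) on \(\R^d\).
\begin{enumerate}
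\item[(i)] A \emph{coefficient} is a measurable function \(a\) on \(\R_+\times\R^d\times M\) such that \(a(t,x)\triangleq a(t,x,\cdot)\in\cA\) for all \((t,x)\). A \emph{solution} is a probability measure on \(\Omega\) under which \(X\) is a semimartingale with local characteristics \((0,c^{a(t,X_{t-})},K^{a(t,X_{t-})})\).
\item[(ii)] \(\mathcal C(\eta)\) is the set of probability measures under which \(X\) is a semimartingale with initial law \(\eta\) and local characteristics \((0,c^{\alpha_t},K^{\alpha_t})\) for some \(\cA\)-valued process \(\alpha\). Here \(\alpha_t(\omega)(m)\) is required to be measurable for the product of the predictable \(\sigma\)-field and \(\mathcal M\).
\item[(iii)] The \emph{Krylov property} holds for \(\eta\) if for all \(T>0\)
\[
\lim_{\delta\searrow0}\ \sup\Big\{E^P\Big[\int_0^T\1_D(t,X_t)\,dt\Big]\colon P\in\mathcal C(\eta),\ D\text{ Borel},\ \Leb(D)\le\delta\Big\}=0.
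\]
\end{enumerate}
\end{definition}

\subsection{A Necessary and Sufficient Condition for Existence}
\begin{condition}\label{cond:convex}
\emph{Convexity property of \(\cA\):} There are a constant \(Q<\infty\) and a function \(\Psi\colon\cA\to[0,Q]\) such that for all \(a,a'\in\cA\)
\begin{equation}\label{eq:convex}
\frac{\Psi(a)+\Psi(a')}2\ \ge\ \Psi\Big(\frac{a+a'}2\Big)+\Big\|\frac{a-a'}2\Big\|_\infty^2.
\end{equation}
\end{condition}

\begin{condition}\label{cond:ac}
\emph{Density property of \(\eta\):} For every \(t>0\) the measure \(\eta*p_t\) has a Lebesgue density \(q_t\).
\end{condition}

Condition \ref{cond:ac} holds for every noise if \(\eta\) is absolutely continuous. It holds for every \(\eta\) if the measures \(p_t\), \(t>0\), are absolutely continuous. This is the case when the total L\'evy measure is infinite and absolutely continuous, see \cite[Theorem 27.7]{Sat}.

We call \(\Phi\in C^2(\R_+)\) an \emph{entropy function} if \(\Phi(0)=\Phi'(0)=0\) and \(0\le r\Phi''(r)\le1\) for all \(r>0\). An example is \((1+r)\log(1+r)-r\). We start with the existence theorem.

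\begin{theorem}\label{theo:1}
Fix any noise and assume Conditions \ref{cond:convex} and \ref{cond:ac}. Then every coefficient has a solution with initial law \(\eta\), and the Krylov property holds for \(\eta\). Moreover, under each \(P\in\mathcal C(\eta)\) the random variable \(X_t\) has a density \(\rho_t\) for a.a. \(t\), and for all \(T>0\) and all entropy functions \(\Phi\)
\begin{equation}\label{eq:entropy}
\int_0^T\!\!\int\Phi(\rho_t(x))\,dx\,dt\ \le\ \int_0^T\!\!\int\Phi(q_{\lambda t/2}(x))\,dx\,dt+\frac{2QT}{\lambda^2}.
\end{equation}
\end{theorem}

The constant in \eqref{eq:entropy} depends neither on the noise nor on the dimension. The next theorem is a strong converse.

\begin{theorem}\label{theo:2}
Assume that \(\cA\) is closed and violates Condition \ref{cond:convex}. Let \(\nu\) be any symmetric L\'evy measure on \(\R^d\) with infinite mass. Then there are a radial marking \(\ell\) and a time-independent coefficient \(a\) which, for the noise of \((\nu,\ell)\), has no solution for any initial law. More precisely, if \(P\) is a probability measure and \(\tau\) is a stopping time such that \(X_{\cdot\wedge\tau}\) is a \(P\)-semimartingale with local characteristics
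\[
\big(0,\ 0,\ \1\{t\le\tau\}\,a(X_{t-},\ell(y))\,\nu(dy)\big),
\]
then \(P(\tau=0)=1\).
\end{theorem}

Together they give the announced characterization.

\begin{corollary}\label{coro:iff}
Let \(\cA\) be closed and let \(\nu\) be a symmetric L\'evy measure on \(\R^d\) with infinite mass. For the noises of \((\nu,\ell)\) the following are equivalent:
\begin{enumerate}
\item[\textup{(i)}] Condition \ref{cond:convex} holds.
\item[\textup{(ii)}] For every marking, the Krylov property holds for all absolutely continuous initial laws.
\item[\textup{(iii)}] For every marking, every coefficient has a solution for all absolutely continuous initial laws.
\item[\textup{(iv)}] For every marking, every time-independent coefficient has a solution for at least one initial law.
\end{enumerate}
If the measures \(p_t\), \(t>0\), are absolutely continuous, one may allow all initial laws in \textup{(ii)} and \textup{(iii)}.
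\end{corollary}
\begin{proof}
Theorem \ref{theo:1} gives (i) \(\Rightarrow\) (ii). In Sections \ref{sec:approx} and \ref{sec:mp} existence is deduced from the Krylov property alone, which gives (ii) \(\Rightarrow\) (iii). The implication (iii) \(\Rightarrow\) (iv) is trivial and (iv) \(\Rightarrow\) (i) is Theorem \ref{theo:2}.
\end{proof}

Condition \ref{cond:ac} cannot be removed from Theorem \ref{theo:1}, even for a single mark. The following is proven in Appendix \ref{app}.

\begin{proposition}\label{prop:initial}
Let \(d=1\), let \(M\) be a point and let \(\cA=[1,2]\). There are a noise and a coefficient which has no solution with initial law \(\delta_0\).
\end{proposition}

The next examples illustrate Condition \ref{cond:convex}.

\begin{example}\label{ex}
\begin{enumerate}
\item[(a)] Let \(g\) map \(M\) into the unit ball of a real Hilbert space \(H\), and suppose that each \(a\in\cA\) has the form \(\langle v,g(\cdot)\rangle_H\) with \(\|v\|_H\le R\). By the parallelogram identity,
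\[
\Psi(a)\triangleq\inf\{\|v\|_H^2\colon\langle v,g(\cdot)\rangle_H=a\}
\]
satisfies \eqref{eq:convex}, so that Condition \ref{cond:convex} holds with \(Q=R^2\). In particular, it holds if \(M\) is finite. Theorem \ref{theo:1} therefore applies to \(\sum_{m=1}^Na_m(t,x)\cL^m\) for arbitrary symmetric L\'evy generators \(\cL^m\) and arbitrary Borel functions \(a_m\) with values in \([\lambda,\Lambda]\). This includes uniformly elliptic diffusions without drift, because a compact set of positive definite matrices lies in the interior of a polytope of such matrices.
\item[(b)] Let \(M=\mathbb N\) and \(\cA=\prod_m[\lambda_m,\Lambda_m]\). Then Condition \ref{cond:convex} holds if, and only if,
\[
\sum_m(\Lambda_m-\lambda_m)^2<\infty.
\]
For sufficiency take \(\Psi(a)=\sum_m(a_m-\lambda_m)^2\). For necessity start at the center of \(\cA\) and move one coordinate after the other to the endpoint where \(\Psi\) is larger. By \eqref{eq:convex}, step \(m\) increases \(\Psi\) by at least \((\Lambda_m-\lambda_m)^2/4\).
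\item[(c)] The set of non-decreasing functions \([0,1]\to[1,2]\) violates Condition \ref{cond:convex}. Indeed, for a dyadic interval \(I\) let \(a_I-1\) be the distribution function of the uniform law on \(I\). By \eqref{eq:convex}, one of the two halves \(I'\) of \(I\) satisfies \(\Psi(a_{I'})\ge\Psi(a_I)+1/4\).
\end{enumerate}
\end{example}

\subsection{Application: Uniformly Elliptic Jump Kernels}
We return to the kernels \eqref{eq:kernel}. By a solution we mean the law of a semimartingale with local characteristics \((0,0,k(t,X_{t-},y)\nu(dy))\). If \(\nu\) is finite, a solution can always be constructed jump by jump. This is the only case in which ellipticity suffices.

\begin{corollary}\label{coro:kernel}
Let \(\nu\) be a symmetric L\'evy measure on \(\R^d\) with infinite mass and let \(0<\lambda<\Lambda\).
\begin{enumerate}
\item[\textup{(i)}] There is a time-independent Borel function \(k\) as in \eqref{eq:kernel} which has no solution for any initial law. It can be chosen radial and smooth in \(y\ne0\), with \(|\partial_y^\beta k(x,y)|\le C_\beta\|y\|^{-|\beta|}\) for all multi-indices \(\beta\).
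\item[\textup{(ii)}] Let \(k\) be a Borel function as in \eqref{eq:kernel} such that \(k(t,x,y)=\langle v(t,x),g(y)\rangle_H\) for bounded maps \(v\) and \(g\) into a Hilbert space. Then there is a solution for every initial law satisfying Condition \ref{cond:ac}.
\end{enumerate}
\end{corollary}
\begin{proof}
For (i) apply Theorem \ref{theo:2} to \(\cA=[\lambda,\Lambda]^{\mathbb N}\), using Example \ref{ex} (b). The smoothness is explained in Remark \ref{rem:robust} below. For (ii) let \(M=\R^d\), take an even Borel map with \(\ell(y)\in\{y,-y\}\), and let \(\cA\) be the convex hull of the functions \(k(t,x,\cdot)\). Then use Example \ref{ex} (a) and Theorem \ref{theo:1}.
\end{proof}

Since no lower bound on the order of the noise is needed, we can treat equations driven by L\'evy processes with very few small jumps. The next result covers, for instance, \(j(y)=\|y\|^{-d}(1+\|y\|^2)^{-1}\), for which \(\psi\) grows only logarithmically.

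\begin{corollary}
Let \(L\) be a symmetric pure jump L\'evy process in \(\R^d\) with a positive, non-integrable L\'evy density \(j\in C^\infty(\R^d\setminus\{0\})\) such that \(|\partial^\beta j(y)|\le C_\beta\|y\|^{-|\beta|}j(y)\) for all \(\beta\). Let \(\sigma\) be a Borel function with values in the invertible \(d\times d\) matrices such that \(\sigma\) and \(\sigma^{-1}\) are bounded. Then \(dX_t=\sigma(t,X_{t-})\,dL_t\) has a weak solution for every initial law.
\end{corollary}
\begin{proof}
By \cite[Theorem III.2.26]{JS} we have to solve \eqref{eq:kernel} for \(\nu(dy)=j(y)dy\) and \(k=\kappa(\sigma(t,x),y)\), where \(\kappa(S,y)\triangleq j(S^{-1}y)/(|\det S|\,j(y))\). For \(S\) in a compact set of invertible matrices, the assumption on \(j\) shows that \(\kappa\), \(1/\kappa\) and each \(S\)-derivative of \(\kappa\) are bounded uniformly in \(y\). Multiplying by a cutoff function in \(S\) and expanding in a real Fourier series on a cube, we get \(\kappa(S,y)=\sum_n\delta_ne_n(S)\kappa_n(y)\) on the range of \(\sigma\), with \(|e_n|,|\kappa_n|\le1\) and summable \(\delta_n\ge0\). Now apply Corollary \ref{coro:kernel} (ii) with \(v=(\sqrt{\delta_n}\,e_n(\sigma))_n\) and \(g=(\sqrt{\delta_n}\,\kappa_n)_n\).
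\end{proof}

\section{Proof of Theorem \ref{theo:1}}\label{sec:ex}
We first prove an inequality for finitely many marks and deduce the entropy estimate and the Krylov property from it. Afterwards we approximate the coefficient by continuous ones and pass to the limit.

Define a finite measure on \(M\) by
\[
\pi(dm)\triangleq\operatorname{tr}\Sigma(dm)+\int_{\R^d}(1\wedge\|y\|^2)F(dy,dm).
\]
We assume \(\pi\ne0\), since otherwise \(X\) is constant and there is nothing to prove. By Taylor's formula there is a constant \(C=C(d)\) such that
\begin{equation}\label{eq:L1}
\|\cL_af\|_{L^1}\le C\|a\|_{L^1(\pi)}\|f\|_{W^{2,1}},\qquad|\psi_a(\xi)|\le(2+\|\xi\|^2)\|a\|_{L^1(\pi)}.
\end{equation}

\subsection{A Two-Point Inequality}
Fix an entropy function \(\Phi\) and a finite measurable partition of \(M\). Let \(M_1,\dots,M_N\) be its cells of positive \(\pi\)-measure, and put
\[
(\Pi a)_i\triangleq\frac1{\pi(M_i)}\int_{M_i}a\,d\pi,\qquad\bar a\triangleq\sum_{i=1}^N(\Pi a)_i\1_{M_i},\qquad\cL^i\triangleq\cL_{\1_{M_i}}.
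\]
Then \(\cL=\sum_i\cL^i\). The closure \(\cW\) of \(\Pi\cA\) is a compact convex subset of \([\lambda,\Lambda]^N\).

\begin{lemma}\label{lem:smooth}
There is a smooth function \(\Psi_*\) on a neighborhood of \(\cW\), with values in \([0,4Q]\), such that for all \(w,w'\in\cW\)
\[
\Psi_*(w)+\langle\nabla\Psi_*(w),w'-w\rangle\le\Psi_*(w')-\|w'-w\|_\infty^2.
\]
\end{lemma}
\begin{proof}
We may assume that \(\cW\) is not a point. As \(\Pi\) is linear and contracts the supremum norm, \(\Psi_0(w)\triangleq\inf\{\Psi(a)\colon a\in\cA,\ \Pi a=w\}\) satisfies \eqref{eq:convex} on \(\Pi\cA\). Being bounded and midpoint convex, \(\Psi_0\) is continuous on the relative interior \(\cW^\circ\) of \(\Pi\cA\), which is also the relative interior of \(\cW\). Let \(\varphi\) be a smooth probability density on the affine hull of \(\cW\) with compact support in \(\cW^\circ\), and set
\[
\Psi_*(w)\triangleq4\int\Psi_0\Big(\frac{w+v}2\Big)\varphi(v)\,dv.
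\]
The set \(\frac12(\cW+\operatorname{supp}\varphi)\) is a compact subset of \(\cW^\circ\). Hence \(\Psi_*\) is defined and smooth on a relative neighborhood of \(\cW\), and we extend it by composing with the orthogonal projection onto the affine hull. The factor \(4\) ensures that \(\Psi_*\) satisfies \eqref{eq:convex} on \(\cW\). Therefore \(r\mapsto\Psi_*(w+r(w'-w))\) has second derivative at least \(2\|w'-w\|_\infty^2\) on \([0,1]\), and Taylor's formula gives the claim.
\end{proof}

On the cone \(\mathcal K\triangleq\{U=(u,uw)\colon u>0,\ w\in\cW\}\subset\R^{1+N}\), and near it, we define
\[
B(U)\triangleq u\,\Psi_*(w).
\]
Its gradient \(\nabla B(U)=(\Psi_*(w)-\langle\nabla\Psi_*(w),w\rangle,\nabla\Psi_*(w))\) is bounded on \(\mathcal K\). We write \(u_i=uw_i\).

\begin{lemma}\label{lem:twopoint}
For all \(U,U'\in\mathcal K\) and \(i=1,\dots,N\)
\[
\big(\Phi'(u')-\Phi'(u)\big)\Big(u_i'-u_i-\frac\lambda2(u'-u)\Big)+\frac1{4\lambda}\big\langle\nabla B(U')-\nabla B(U),U'-U\big\rangle\ge0.
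\]
\end{lemma}
\begin{proof}
By symmetry we may assume \(u\le u'\). Set \(r\triangleq\Phi'(u')-\Phi'(u)\) and \(s\triangleq\|w'-w\|_\infty\). Since \(\Phi\) is an entropy function, \(0\le ur\le u'-u\). Moreover,
\[
u_i'-u_i=w_i'(u'-u)+u(w_i'-w_i)\ge\lambda(u'-u)-us.
\]
Thus the first term is at least \(u(\lambda r^2/2-rs)\). Next, \(\langle\nabla B(U),U\rangle=B(U)\), and Lemma \ref{lem:smooth} gives \(\langle\nabla B(U),U'\rangle\le B(U')-u's^2\). Using these relations also with \(U\) and \(U'\) interchanged, we get
\[
\big\langle\nabla B(U')-\nabla B(U),U'-U\big\rangle\ge(u+u')s^2\ge2us^2.
\]
The whole expression is therefore at least \(u(\lambda r-s)^2/(2\lambda)\).
\end{proof}

\begin{lemma}\label{lem:integrated}
Let \(U=(u,u_1,\dots,u_N)\colon\R^d\to\mathcal K\) be smooth, and suppose that \(U\) and each of its derivatives is bounded and integrable. Then
\[
\int\Phi'(u)\Big(\sum_{i=1}^N\cL^iu_i-\frac\lambda2\cL u\Big)dx\le-\frac1{4\lambda}\int\langle\nabla B(U),\cL U\rangle\,dx.
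\]
\end{lemma}
\begin{proof}
For a linear operator \(G\), acting componentwise, put
\[
I_i(G)\triangleq\int\Big(\Phi'(u)\Big(Gu_i-\frac\lambda2Gu\Big)+\frac1{4\lambda}\langle\nabla B(U),GU\rangle\Big)dx.
\]
Let \(G_yf\triangleq\frac12(f(\cdot+y)+f(\cdot-y))-f\). For bounded \(g\) and integrable \(f\) we have
\[
\int g\,G_yf\,dx=-\frac12\int\big(g(x+y)-g(x)\big)\big(f(x+y)-f(x)\big)dx.
\]
As \(\Phi'(u)\) and \(\nabla B(U)\) are bounded, Lemma \ref{lem:twopoint} yields \(I_i(G_y)\le0\). Because \(2r^{-2}G_{ry}U\) converges in \(L^1\) to the second directional derivative \(\partial_y^2U\) as \(r\to0\), also \(I_i(\partial_y^2)\le0\). The operator \(\cL^i\) is a finite sum of operators \(\partial_y^2\) plus the integral of \(G_y\) against a L\'evy measure. Applied to \(U\), this integral converges in \(L^1\). Hence \(I_i(\cL^i)\le0\), and it remains to sum over \(i\).
\end{proof}

\subsection{The Entropy Estimate and the Krylov Property}
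Let \(P\in\mathcal C(\eta)\) with process \(\alpha\), and let \(\mu_t\) be the law of \(X_t\). Let \(\gamma\) be the centered Gaussian density with covariance \(\varepsilon\,\mathrm{Id}\) and set \(\gamma_r\triangleq\gamma*p_r\). These functions are positive and smooth, each derivative is bounded in \(L^1\cap L^\infty\) uniformly in \(r\), and \(\partial_r\gamma_r=\cL\gamma_r\). Define
\[
U(s,r,x)=(u,u_1,\dots,u_N)(s,r,x)\triangleq E^P\big[(1,\Pi\alpha_s)\,\gamma_r(x-X_s)\big].
\]
Since \(\cW\) is closed and convex, \(U\) takes values in \(\mathcal K\), and Lemma \ref{lem:integrated} applies to \(U(s,r,\cdot)\). As \(\int u\,dx=1\) and \(\partial_rU=\cL U\), the function \(J(s,r)\triangleq\int B(U(s,r,x))\,dx\) satisfies
\begin{equation}\label{eq:J}
0\le J\le4Q,\qquad\partial_rJ=\int\langle\nabla B(U),\cL U\rangle\,dx.
\end{equation}
Here and below, Fubini's theorem is justified by \eqref{eq:L1} and the boundedness of \(\nabla B(U)\) and \(\Phi'(u)\).

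Fix \(t>0\) and let the smoothing time decrease along \(r(s)\triangleq\lambda(t-s)/2\), \(s\in[0,t]\). By It\^o's formula and the symmetry of \(K^{\alpha_s}\), the function \(s\mapsto u(s,r(s),x)\) is Lipschitz continuous with derivative
\[
E^P\Big[\Big(\cL_{\alpha_s}\gamma_{r(s)}-\frac\lambda2\cL\gamma_{r(s)}\Big)(x-X_s)\Big]=\Big(\sum_{i=1}^N\cL^iu_i-\frac\lambda2\cL u\Big)(s,r(s),x)+R(s,x),
\]
where \(R(s,x)\triangleq E^P[(\cL_{\alpha_s-\bar\alpha_s}\gamma_{r(s)})(x-X_s)]\). We multiply by \(\Phi'(u)\), integrate over \(s\) and \(x\), and use Lemma \ref{lem:integrated}, \eqref{eq:J} and \eqref{eq:L1}. This gives
\begin{align*}
\int\Phi(\gamma*\mu_t)\,dx\le\int\Phi(\gamma*q_{\lambda t/2})\,dx&-\frac1{4\lambda}\int_0^t(\partial_rJ)\Big(s,\frac{\lambda(t-s)}2\Big)ds\\
&+C'\int_0^tE^P\big[\|\alpha_s-\bar\alpha_s\|_{L^1(\pi)}\big]ds,
\end{align*}
where \(C'\) does not depend on the partition. Now we integrate over \(t\in[0,T]\). The second term on the right contributes
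\[
\frac1{4\lambda}\cdot\frac2\lambda\int_0^T\Big(J(s,0)-J\Big(s,\frac{\lambda(T-s)}2\Big)\Big)ds\le\frac{2QT}{\lambda^2}.
\]
Along a refining sequence of partitions which generates \(\mathcal M\), the contribution of the third term tends to zero by martingale convergence and dominated convergence. Applying Jensen's inequality to the first term, we arrive at
\begin{equation}\label{eq:mollified}
\int_0^T\!\!\int\Phi(\gamma*\mu_t)\,dx\,dt\le\int_0^T\!\!\int\Phi(q_{\lambda t/2})\,dx\,dt+\frac{2QT}{\lambda^2}.
\end{equation}

Next we choose a suitable \(\Phi\). The function \(\vartheta(r)\triangleq\int_0^T\int(q_{\lambda t/2}-r)^+dx\,dt\) decreases to zero as \(r\to\infty\). Take \(r_n>0\) with \(r_{n+1}\ge2r_n\) and \(\vartheta(r_n)\le2^{-n}\), and a continuous function \(\varphi\not\equiv0\) with support in \([1,2]\) and values in \([0,1/2]\). Then \(\Phi''(r)\triangleq\sum_nr_n^{-1}\varphi(r/r_n)\) defines an entropy function with \(\Phi(r)/r\nearrow\infty\), and
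\[
\int_0^T\!\!\int\Phi(q_{\lambda t/2})\,dx\,dt=\int_0^\infty\Phi''(r)\vartheta(r)\,dr\le1.
\]
For large \(R\) and all \(r\ge0\) we have \(r\le R+R\Phi(r)/\Phi(R)\). Using this in \eqref{eq:mollified} and letting \(\varepsilon\to0\), the portmanteau theorem shows that for relatively open \(D\subset[0,T]\times\R^d\)
\[
E^P\Big[\int_0^T\1_D(t,X_t)\,dt\Big]\le R\,\Leb(D)+\frac R{\Phi(R)}\Big(1+\frac{2QT}{\lambda^2}\Big).
\]
By outer regularity this extends to Borel sets. As \(\Phi\) does not depend on \(P\), the Krylov property follows.

In particular, \(\mu_t(dx)dt\) is absolutely continuous, so \(\mu_t\) has a density \(\rho_t\) for a.a. \(t\). For these \(t\) we have \(\gamma*\mu_t\to\rho_t\) in \(L^1\) as \(\varepsilon\to0\). Thus \eqref{eq:mollified} and Fatou's lemma give \eqref{eq:entropy} for every entropy function.

\subsection{The Approximation Sequence and its Tightness}\label{sec:approx}
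In the rest of this section we only use the Krylov property. The passage from such a property to existence follows Krylov \cite{Kry}, see also \cite{Kuh}.

Let \(a\) be a coefficient. The space \(L^1(\pi)\) is separable, so there is a sequence \((b_j)\subset\cA\) which is dense in \(\cA\) for its norm. Replacing \(a(t,x)\) by the first nearest point among \(b_1,\dots,b_n\), we obtain finitely valued Borel maps which converge pointwise to \(a\) in \(L^1(\pi)\). We extend them evenly to negative times, mollify the indicators of their level sets and pass to a diagonal subsequence. This produces finite sums
\[
a^n(t,x)=\sum_j\chi_j^n(t,x)\,b_j,\qquad\chi^n_j\ge0\text{ continuous},\qquad\sum_j\chi_j^n=1,
\]
such that
\begin{equation}\label{eq:ae}
\|a^n(t,x)-a(t,x)\|_{L^1(\pi)}\to0\quad\text{for a.a. }(t,x).
\end{equation}
Each \(a^n\) is a coefficient, because \(\cA\) is convex.

We use the existence theorem for continuous characteristics, see \cite[Corollary IX.2.33]{JS} and \cite[Section 2.3]{Cri}. It provides a solution for every initial law if the Markovian local characteristics are bounded, satisfy \(\sup_{t,x}K(t,x;\{\|y\|>R\})\to0\) as \(R\to\infty\), and if the drift, the modified second characteristic and \(\int g\,dK\) are continuous in \(x\) for all bounded continuous \(g\) vanishing near the origin. For \(a^n\) these hypotheses are evident. Let \(P^n\in\mathcal C(\eta)\) be a solution for \(a^n\).

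Under \(P^n\) the drift vanishes, and the other two local characteristics are dominated by those of the constant weight \(\Lambda\). Hence the intensity of jumps larger than \(R\) tends to zero uniformly, and the integrated modified second characteristic and the compensators of \(\sum_{s\le\cdot}g(\Delta X_s)\), with \(g\) as above, are Lipschitz continuous uniformly in \(n\). By \cite[Theorem VI.4.18]{JS}, these properties and the fixed initial law imply tightness. Passing to a subsequence, we assume that \(P^n\to P\) weakly. The initial law of \(P\) is \(\eta\).

\subsection{Martingale Problem Argument}\label{sec:mp}
Let \(\mathcal T\) be the co-countable set of times at which \(X\) is \(P\)-a.s. continuous. For \(t\in\mathcal T\) the laws of \(X_t\) converge weakly. Therefore the occupation measures on \([0,T]\times\R^d\) converge weakly. By the portmanteau theorem and outer regularity, the limit relation in Definition \ref{def:sol} (iii) stays true when \(P\) is added to \(\mathcal C(\eta)\).

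Fix \(\xi\in\R^d\) and set
\[
g_n(t,x)\triangleq\psi_{a^n(t,x)}(\xi)e^{\ii\langle\xi,x\rangle},\qquad g(t,x)\triangleq\psi_{a(t,x)}(\xi)e^{\ii\langle\xi,x\rangle}.
\]
The functions \(g_n\) are continuous and uniformly bounded, and \(g_n\to g\) a.e. by \eqref{eq:L1} and \eqref{eq:ae}. By tightness the occupation measures are uniformly small outside a large compact set. On this set we apply Egorov's theorem and the Krylov property. We obtain
\begin{equation}\label{eq:uniform}
\lim_{k\to\infty}\ \sup_{P'\in\{P,P^1,P^2,\dots\}}E^{P'}\Big[\int_0^T|g_k-g|(t,X_t)\,dt\Big]=0.
\end{equation}
Put \(Y^g_t\triangleq e^{\ii\langle\xi,X_t\rangle}+\int_0^tg(s,X_s)\,ds\). Let \(s<t\) belong to \(\mathcal T\) and let \(Z\) be a bounded continuous function of finitely many \(X_r\) with \(r\in\mathcal T\cap[0,s]\). By It\^o's formula,
\[
E^{P^n}\big[Z\,(Y^{g_n}_t-Y^{g_n}_s)\big]=0.
\]
We replace \(g_n\) by \(g_k\), let \(n\to\infty\) by the continuous mapping theorem, and then let \(k\to\infty\). The errors vanish by \eqref{eq:uniform}, so that \(E^P[Z(Y^g_t-Y^g_s)]=0\). As \(Y^g\) is right-continuous and bounded on finite time intervals, it is a \(P\)-martingale. By \cite[Theorem II.2.42]{JS}, this martingale property for all \(\xi\) means that \(X\) is a \(P\)-semimartingale with local characteristics \((0,c^{a(t,X_{t-})},K^{a(t,X_{t-})})\). Theorem \ref{theo:1} is proven. \qed

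\section{Proof of Theorem \ref{theo:2}}\label{sec:nonex}
Throughout this section Condition \ref{cond:convex} fails. We first show that this produces martingales on which some element of \(\cA\) is very large, although each fixed element stays moderate. Then we convert them into trigonometric polynomials, assign frequencies and jump sizes, and define the coefficient.

Fix \(a^0\in\cA\). For a finite linear combination \(z\) of Dirac measures on \(M\) we write \(z(a)=\int a\,dz\) and
\[
H(z)\triangleq\sup_{a\in\cA}z(a-a^0).
\]
The function \(H\) is non-negative, subadditive and positively homogeneous, and \(H(\pm\delta_m)\le\Lambda\).

\subsection{A Martingale Consequence of the Lack of Convexity}
Let \(\sigma_1,\sigma_2,\dots\) be independent symmetric signs. A \emph{walk} is a finite sequence
\[
Z_n=\sum_{i=1}^nv_i\sigma_i\delta_{m_i},\qquad n=0,\dots,N,
\]
where the marks \(m_i\) are deterministic and \(v_i\) is a real function of \(\sigma_1,\dots,\sigma_{i-1}\). We write \(S_n\triangleq(v_1^2+\dots+v_n^2)^{1/2}\).

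\begin{lemma}\label{lem:walk}
For all \(R>0\) and \(\varepsilon\in(0,1)\) there is a walk with \(S_N\le1\) and
\[
\mathbb P\Big(\max_{n\le N}H(Z_n)>R\Big)>1-\varepsilon.
\]
\end{lemma}
\begin{proof}
We assume that the claim fails for some \(R\) and \(\varepsilon\) and deduce Condition \ref{cond:convex}.

\emph{Step 1.} Consider a walk with \(S_N\le1\). Let \(\tau_0\triangleq0\) and let \(\tau_{j+1}\) be the first \(n\in(\tau_j,N]\) with \(H(Z_n-Z_{\tau_j})>R\), or \(\infty\) if there is none. Given the signs up to a finite \(\tau_j\), the remaining increments form a walk of the same kind. Thus \(\mathbb P(\tau_j<\infty)\le(1-\varepsilon)^j\). On each of the pieces into which these times cut the walk, \(H\) of the increment is at most \(R+\Lambda\). By subadditivity,
\[
\mathbb E[H(Z_N)]\le C\triangleq(R+\Lambda)/\varepsilon.
\]

\emph{Step 2.} Consider an arbitrary walk. Write \(Z=\sum_{j\ge0}Z^j\), where \(Z^0\) consists of the steps \(n\) with \(S_n\le1\), and \(Z^j\), \(j\ge1\), of those with \(2^{j-1}<S_n\le2^j\). As \(S_n\) is a function of \(\sigma_1,\dots,\sigma_{n-1}\), each \(2^{-j}Z^j\) is a walk as in Step 1. For \(j\ge1\), the event that \(n\) is the first index with \(S_n>2^{j-1}\) is determined by \(\sigma_1,\dots,\sigma_{n-1}\), and on this event \(Z^j\) does not move before step \(n\). Applying Step 1 conditionally, we get \(\mathbb E[H(Z^j_N)]\le C2^j\,\mathbb P(S_N>2^{j-1})\). Summation gives \(\mathbb E[H(Z_N)]\le C+4C\,\mathbb E[S_N]\), and hence
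\begin{equation}\label{eq:type}
\mathbb E\big[H(Z_N)-S_N^2\big]\le C+4C^2.
\end{equation}

\emph{Step 3.} Let \(V(z)\) be the supremum of \(\mathbb E[H(z+Z_N)-S_N^2]\) over all walks. Then \(H\le V\le H+V(0)\), and \(V(0)<\infty\) by \eqref{eq:type}. Given two walks \(Z^+\) and \(Z^-\), form a new one as follows. Its first step is \(v\sigma_1\delta_m\). Then, with fresh signs, it runs through the steps of \(Z^+\) multiplied by \(\1\{\sigma_1=1\}\), and finally through those of \(Z^-\) multiplied by \(\1\{\sigma_1=-1\}\). This shows that for all \(v\in\R\) and \(m\in M\)
\begin{equation}\label{eq:V}
\tfrac12\big(V(z+v\delta_m)+V(z-v\delta_m)\big)\le V(z)+v^2.
\end{equation}
For \(a\in\cA\) define \(V^*(a)\triangleq\sup_z(z(a-a^0)-V(z))\). Since \(V\ge H\), we have \(-V(0)\le V^*\le0\). Suppose that \(a\pm b\in\cA\). Testing \(V^*(a\pm b)\) with \(z\pm v\delta_m\) and using \eqref{eq:V}, we obtain
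\[
\tfrac12\big(V^*(a+b)+V^*(a-b)\big)\ge z(a-a^0)-V(z)+v\,b(m)-v^2.
\]
Choosing \(v=b(m)/2\) and taking the supremum over \(z\) and \(m\), the right side becomes \(V^*(a)+\|b\|_\infty^2/4\). Thus \(\Psi\triangleq4(V^*+V(0))\) satisfies Condition \ref{cond:convex}, which is a contradiction.
\end{proof}

We equip \(\mathbb T^N\triangleq(\R/2\pi\mathbb Z)^N\) with the uniform probability measure.

\begin{lemma}\label{lem:block}
Let \(\mathcal B\subset\cA\) be finite and \(\varepsilon\in(0,1)\). There are \(N\in\mathbb N\), marks \(m_1,\dots,m_N\), real trigonometric polynomials \(g_1,\dots,g_N,\chi\) on \(\mathbb T^N\), an open set \(O\subset\mathbb T^N\) and a finitely valued Borel map \(\alpha\colon\mathbb T^N\to\cA\) such that, with \(\Gamma_\phi\triangleq\sum_ng_n(\phi)\delta_{m_n}\), the following holds:
\begin{enumerate}
\item[\textup{(a)}] \(g_n\) depends only on \(\phi_1,\dots,\phi_n\) and has mean zero in \(\phi_n\).
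\item[\textup{(b)}] \(|\Gamma_\phi(b)|\le\varepsilon\) for all \(b\in\mathcal B\) and \(\phi\in\mathbb T^N\).
\item[\textup{(c)}] \(\Gamma_\phi(\alpha(\phi)-a^0)\ge\1_O(\phi)\) for all \(\phi\in\mathbb T^N\).
\item[\textup{(d)}] \(\chi\ge1-\1_O\) and the mean of \(\chi\) is at most \(\varepsilon\).
\end{enumerate}
\end{lemma}
\begin{proof}
Choose \(R_0>0\) with \(|\mathcal B|\Lambda^2/R_0^2\le\varepsilon/2\) and put \(R\triangleq(R_0+\Lambda)/\varepsilon\). Take the walk from Lemma \ref{lem:walk} for \(R\) and \(\varepsilon/2\). For \(b\in\mathcal B\) the martingale \(Z_n(b)\) has steps bounded by \(\Lambda\) and variance at most \(\Lambda^2\). By Doob's maximal inequality,
\[
\mathbb P\Big(\max_{n\le N}\max_{b\in\mathcal B}|Z_n(b)|>R_0\Big)\le\frac\varepsilon2.
\]
Stop the walk as soon as \(H(Z_n)>R\) or \(\max_{b\in\mathcal B}|Z_n(b)|>R_0\), and divide it by \(R\). Its terminal value \(\widetilde\Gamma\) satisfies \(|\widetilde\Gamma(b)|\le\varepsilon\) for all \(b\in\mathcal B\), and \(\mathbb P(H(\widetilde\Gamma)>1)>1-\varepsilon\).

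Realize the signs on \(\mathbb T^N\) as \(\sigma_n=\operatorname{sgn}\cos\phi_n\). Then \(\widetilde\Gamma=\sum_n\widetilde g_n\delta_{m_n}\) with bounded functions \(\widetilde g_n\) satisfying (a). Let \(g_n\) be the convolution of \(\widetilde g_n\) with a product Fej\'er kernel, the same for all \(n\). This preserves (a) and (b). As the order of the kernel grows, \(g_n\to\widetilde g_n\) in \(L^1\). Thus, for a large order, the set \(\{\phi\colon H(\Gamma_\phi)>1\}\) has measure greater than \(1-\varepsilon\).

This set is the union of the open sets \(\{\phi\colon\Gamma_\phi(a-a^0)>1\}\), \(a\in\cA\). By inner regularity, finitely many of them have a union \(O\) of measure greater than \(1-\varepsilon\). For \(\phi\in O\) let \(\alpha(\phi)\) be the first of these finitely many \(a\) whose set contains \(\phi\), and let \(\alpha\triangleq a^0\) off \(O\). This gives (c). Finally, the compact set \(\mathbb T^N\setminus O\) has measure less than \(\varepsilon\), so (d) follows from Urysohn's lemma and the Weierstrass approximation theorem.
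\end{proof}

\subsection{Construction of the Marking and the Coefficient}
\emph{The blocks.} We apply Lemma \ref{lem:block} repeatedly and label the objects of the \(k\)-th application by \(k\). Start with \(\theta_1\triangleq1/2\). In step \(k\) use
\[
\varepsilon_k\triangleq2^{-k}\theta_k,\qquad\mathcal B_k\triangleq\{a^0\}\cup\bigcup_{l<k}\operatorname{range}(\alpha^l).
\]
Let \(D_k\in\mathbb N\) bound the degrees of \(g^k_1,\dots,g^k_{N_k},\chi^k\) in each variable, and let \(C_k\ge1\) bound the sum of the absolute values of all their Fourier coefficients. Then set
\[
\theta_{k+1}\triangleq\varepsilon_k/C_k.
\]
Since \(\theta_{k+1}\le\theta_k/2\), we have
\begin{equation}\label{eq:theta}
\sum_{l\ge1}\theta_l\le1,\qquad C_k\sum_{l>k}\theta_l\le2\varepsilon_k.
\end{equation}
For \(n\le N_k\) let \(I_{k,n}\) be the set of \(j\in\mathbb Z^{N_k}\) with \(\|j\|_\infty\le D_k\) whose last non-zero entry is the \(n\)-th. By (a), the Fourier coefficients \(\widehat g^k_n(j)\) vanish for \(j\notin I_{k,n}\).

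\medskip\noindent
\emph{The frequencies.} Recall that \(\psi(\xi)=\int(1-\cos\langle\xi,y\rangle)\nu(dy)\). The next lemma is the only place where the infinite mass of \(\nu\) is used.

\begin{lemma}\label{lem:freq}
There are vectors \(\xi^k_n\in\R^d\) and pairwise disjoint annuli \(A_{k,n}\) centered at the origin, for \(k\in\mathbb N\) and \(n\le N_k\), such that for all \(j\in I_{k,n}\) the vector \(\zeta^k_j\triangleq\sum_ij_i\xi^k_i\) satisfies
\begin{equation}\label{eq:freq}
\theta_{k+1}\,\psi(\zeta_j^k)\ge1,\qquad\int_{\R^d\setminus A_{k,n}}\big(1-\cos\langle\zeta^k_j,y\rangle\big)\nu(dy)\le\theta_{k+1}\,\psi(\zeta^k_j).
\end{equation}
\end{lemma}
\begin{proof}
The function \(\psi\) is unbounded, because its Gaussian averages \(\int(1-e^{-s\|y\|^2/2})\nu(dy)\) tend to \(\nu(\R^d)=\infty\) as \(s\to\infty\). Moreover, \(\sqrt\psi\) is even and subadditive, because \(\sqrt{2\psi(\xi)}\) is the \(L^2(\nu)\)-norm of \(1-e^{\ii\langle\xi,\cdot\rangle}\).

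We run through the pairs \((k,n)\) in lexicographic order. Let \(r'\) be the inner radius of the previous annulus, with \(r'=1\) at the start. For any choice of \(\xi^k_n\) and all \(j\in I_{k,n}\) we have, since \(j_n\) divides \(D_k!\),
\[
\sqrt{\psi(\zeta^k_j)}\ge\frac{\sqrt{\psi(D_k!\,\xi^k_n)}}{D_k!}-D_k\sum_{i<n}\sqrt{\psi(\xi^k_i)}.
\]
Hence we can choose \(\xi^k_n\) such that for all \(j\in I_{k,n}\)
\[
\theta_{k+1}\,\psi(\zeta^k_j)\ge1+2\nu(\{\|y\|>r'/2\}).
\]
As \(I_{k,n}\) is finite, there is an \(r\in(0,r'/2)\) with \(\int_{\|y\|\le r}(1-\cos\langle\zeta^k_j,y\rangle)\nu(dy)\le1\) for all \(j\in I_{k,n}\). The annulus \(A_{k,n}\triangleq\{r<\|y\|\le r'/2\}\) satisfies \eqref{eq:freq}.
\end{proof}

\noindent
\emph{The marking.} Let \(\ell\triangleq m^k_n\) on \(A_{k,n}\), and let \(\ell\) be constant off the annuli. For the noise of \((\nu,\ell)\), the second inequality in \eqref{eq:freq} gives
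\begin{equation}\label{eq:symbol}
\Big|\frac{\psi_b(\zeta^k_j)}{\psi(\zeta^k_j)}-b(m^k_n)\Big|\le\Lambda\theta_{k+1},\qquad b\in\cA,\ j\in I_{k,n}.
\end{equation}

\noindent
\emph{The coefficient.} Let \(\phi^k(x)\in\mathbb T^{N_k}\) have the coordinates \(\langle\xi^k_n,x\rangle\) modulo \(2\pi\), and set
\[
G_k\triangleq\{x\in\R^d\colon\phi^k(x)\in O^k\},\qquad G\triangleq\limsup_{k\to\infty}G_k.
\]
We define
\begin{equation}\label{eq:coef}
a(x)\triangleq a^0+\1_G(x)\sum_{l=1}^\infty\theta_l\big(\alpha^l(\phi^l(x))-a^0\big).
\end{equation}
By \eqref{eq:theta} the partial sums are convex combinations of elements of \(\cA\), and they converge uniformly on \(M\). Since \(\cA\) is closed, \(a(x)\in\cA\). Each \(\alpha^l\) takes finitely many values, so \(a\) is jointly measurable. Thus \(a\) is a coefficient.

\subsection{Non-Existence of Local Solutions}
Let \(P\) and \(\tau\) be as in Theorem \ref{theo:2}, and consider the occupation measure
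\[
\mu(D)\triangleq E^P\Big[\int_0^{\tau\wedge1}\1_D(X_s)\,ds\Big].
\]
Its mass is at most one. By It\^o's formula, every real or complex \(f\in C_b^2(\R^d)\) satisfies
\begin{equation}\label{eq:occupation}
\Big|\int(\cL_{a(x)}f)(x)\,\mu(dx)\Big|\le2\|f\|_\infty.
\end{equation}
We show that this forces \(\mu=0\), which means that \(P(\tau=0)=1\).

\medskip\noindent
\emph{The process spends no time in \(G\).} Consider the real trigonometric polynomial
\[
f_k(x)\triangleq-\sum_{n=1}^{N_k}\sum_{j\in I_{k,n}}\frac{\widehat g^k_n(j)}{\psi(\zeta^k_j)}\,e^{\ii\langle\zeta^k_j,x\rangle}.
\]
By \eqref{eq:freq} we have \(\|f_k\|_\infty\le C_k\theta_{k+1}=\varepsilon_k\). Write \(\Gamma^k_x\) for \(\Gamma^k_{\phi^k(x)}\). Since \(\cL_be^{\ii\langle\zeta,\cdot\rangle}=-\psi_b(\zeta)e^{\ii\langle\zeta,\cdot\rangle}\), we deduce from \eqref{eq:symbol} that
\begin{equation}\label{eq:Lf}
|\cL_bf_k(x)-\Gamma^k_x(b)|\le\Lambda\theta_{k+1}C_k=\Lambda\varepsilon_k,\qquad b\in\cA,\ x\in\R^d.
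\end{equation}
We apply the linear functional \(\Gamma^k_x\) to \eqref{eq:coef} term by term. By (b), the term \(a^0\) contributes at least \(-\varepsilon_k\), and the terms \(l<k\) together at least \(-2\varepsilon_k\). By (c), the term \(l=k\) contributes at least \(\theta_k\1_{G\cap G_k}(x)\). By \eqref{eq:theta}, the terms \(l>k\) together contribute at least \(-2\Lambda\varepsilon_k\). In view of \eqref{eq:Lf}, this shows that for every \(x\in\R^d\)
\[
(\cL_{a(x)}f_k)(x)\ge\theta_k\1_{G\cap G_k}(x)-3(1+\Lambda)\varepsilon_k.
\]
Now \eqref{eq:occupation} yields
\[
\mu(G\cap G_k)\le(5+3\Lambda)\frac{\varepsilon_k}{\theta_k}=(5+3\Lambda)2^{-k}.
\]
Each point of \(G\) lies in infinitely many of the sets \(G\cap G_k\). By the Borel--Cantelli lemma, \(\mu(G)=0\).

\medskip\noindent
\emph{The process spends no time outside \(G\).} We now know that \(a(x)=a^0\) for \(\mu\)-a.a. \(x\). Using \eqref{eq:occupation} for exponentials, the bound \(\psi_{a^0}\ge\lambda\psi\) and \eqref{eq:freq}, we obtain
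\[
\Big|\int e^{\ii\langle\zeta^k_j,x\rangle}\mu(dx)\Big|\le\frac2{\lambda\psi(\zeta^k_j)}\le\frac{2\theta_{k+1}}\lambda,\qquad0<\|j\|_\infty\le D_k.
\]
Expanding \(\chi^k\) and using (d), it follows that
\[
\mu(\R^d\setminus G_k)\le\int\chi^k(\phi^k(x))\,\mu(dx)\le\varepsilon_k+\frac{2C_k\theta_{k+1}}\lambda=\Big(1+\frac2\lambda\Big)\varepsilon_k.
\]
By Fatou's lemma, \(\mu(\R^d\setminus G)\le\liminf_k\mu(\R^d\setminus G_k)=0\). Hence \(\mu=0\) and Theorem \ref{theo:2} is proven. \qed

\begin{remark}\label{rem:robust}
The construction is stable in three respects.
\begin{enumerate}
\item[(a)] Apart from the bounds and the symmetry in \eqref{eq:kernel}, we only used two properties of the density \(a(x,\ell(y))\): it equals \(a(x,m^k_n)\) on \(A_{k,n}\), and it is the same function of \(y\) for all \(x\notin G\). Consecutive annuli are separated by a factor two in the radius. We may therefore interpolate between them with a smooth radial partition of unity. This gives the derivative bounds in Corollary \ref{coro:kernel} (i).
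\item[(b)] If \(V\subset\R^d\) is a linear subspace with \(\nu(\R^d\setminus V)=\infty\), then \(\psi\) is unbounded on \(V^\perp\) and all frequencies can be taken from \(V^\perp\). The test functions are then constant along \(V\). Consequently, there is still no solution after adding any drift with values in \(V\) and any diffusion coefficient with range in \(V\).
\item[(c)] The measure \(P\) entered only through \eqref{eq:occupation}. Thus the Kolmogorov forward equation, tested against \(C_b^2(\R^d)\), has no probability solution on any time interval either.
\end{enumerate}
\end{remark}

\appendix
\section{Proof of Proposition \ref{prop:initial}}\label{app}
Set \(r_n\triangleq2^{-n^2}\), \(\Sigma\triangleq0\) and \(F\triangleq\frac12\sum_{n\ge1}(\delta_{r_n}+\delta_{-r_n})\). Define
\[
d_n(x)\triangleq\frac{\operatorname{dist}(x,r_{n-1}\mathbb Z)}{r_n},\qquad\Theta(x)\triangleq\limsup_{N\to\infty}\frac1N\sum_{n=1}^Nd_n(x)^2,
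\]
and let \(a(t,x)\triangleq1\) if \(\Theta(x)\ge3t/2\) and \(a(t,x)\triangleq2\) otherwise. Suppose that \(P\) is a solution with initial law \(\delta_0\), and put \(A_t\triangleq\int_0^ta(s,X_s)\,ds\). We show that \(A_t\) can be read off from \(X_t\).

Let \(Y^n_t\) be the number of jumps of size \(r_n\) minus the number of jumps of size \(-r_n\) up to time \(t\). Since \(F\) is symmetric and \(\int|y|F(dy)<\infty\), we have \(X=\sum_nr_nY^n\). Each \(Y^n\) is a martingale with predictable quadratic variation \(A\). It jumps with intensity at most two, so all moments of \(Y^n_t\) are bounded uniformly in \(n\). The square-integrable martingales \((Y^n)^2-A\) have finite variation and no common jumps, and therefore they are orthogonal. The strong law of large numbers for uncorrelated variables with bounded variances shows that for each \(t\)
\[
\frac1N\sum_{n=1}^N(Y^n_t)^2\to A_t\quad\text{a.s.}
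\]
By Chebyshev's inequality and the Borel--Cantelli lemma, a.s. \(|Y^n_t|\le n\) for all large \(n\). As \(\sum_{l<n}r_lY^l_t\in r_{n-1}\mathbb Z\), it follows that \(d_n(X_t)=|Y^n_t|+O(n4^{-n})\). Hence \(\Theta(X_t)=A_t\) a.s.

By Fubini's theorem, a.s. the Lipschitz function \(z_t\triangleq A_t-3t/2\) satisfies, for a.a. \(t\),
\[
\dot z_t=-\tfrac12\ \text{ if }z_t\ge0,\qquad\dot z_t=\tfrac12\ \text{ if }z_t<0.
\]
Then \(z^2\) is non-increasing. Since \(z_0=0\), we get \(z\equiv0\), which contradicts \(\dot z_t=-1/2\). \qed

\end{document}
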